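# The spectral gap for the porous medium equation with fractional pressure in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caffarelli and Vázquez proved that solutions of $u_t=\nabla\cdot(u\nabla(-\Delta)^{-s}u)$ approach a Barenblatt profile, and asked whether the entropy is controlled by its dissipation. This was known only in dimension one. We prove it for all $n\ge2$ and all $0<s<1$, with an explicit constant, and deduce exponential convergence in self-similar variables. For $s\le 1/2$, and for the Coulomb interaction with $n\ge3$, we obtain the sharp constant for every uniformly convex confining potential.

## 1. Introduction and results

Throughout, $n\ge2$, $0<s\le1$, $2s<n$, and
$$\gamma=n-2s,\qquad k=2-2s,\qquad N=n+k=\gamma+2 .$$
Write $K\rho=(-\Delta)^{-s}\rho=c_{n,s}|x|^{-\gamma}*\rho$. The squared $\dot H^{-s}$ norm is $\|\rho\|^2=\int\rho K\rho$.

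The equation of Caffarelli and Vázquez [6, 7] is
$$u_t=\nabla\cdot(u\nabla Ku).\tag{1}$$
With $\beta=1/N$, the substitution $u(x,t)=(1+t)^{-n\beta}v\big(x(1+t)^{-\beta},\log(1+t)\big)$ turns it into
$$v_t=\nabla\cdot\big(v\nabla(Kv+V)\big)\tag{2}$$
with $V=\frac\beta2|x|^2$. More generally, let $V\in C^1$ be *$\Lambda$-convex*, meaning that $\Lambda>0$ and $V-\frac\Lambda2|x|^2$ is convex. The entropy of (2) and its dissipation are
$$E(\rho)=\tfrac12\|\rho\|^2+\int V\rho,\qquad I(\rho)=\int\rho\,|\nabla K\rho+\nabla V|^2 .$$

Among nonnegative measures of mass $M$, the entropy has a unique minimizer $\rho_*$, which is compactly supported [17]. Put $E_*=E(\rho_*)$. For quadratic $V$, the minimizer is the Barenblatt profile $a(R^2-|x|^2)_+^{1-s}$ [1, 7].

The last section of [7] poses the *spectral gap* problem. With the entropy normalized to vanish at equilibrium, it asks whether, for some $\kappa>0$,
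$$I(\rho)\ge2\kappa\Lambda\,\big(E(\rho)-E_*\big).\tag{3}$$

### Previous results

- Convergence to $\rho_*$, without a rate, is proved in [7].
- For the local equation $s=0$, (3) holds with $\kappa=1$ [9].
- For $n=1$, Carrillo, Huang, Santos and Vázquez [8] proved (3) with $\kappa=1$. They use the convexity of the Riesz kernel on a half-line, which has no analogue for $n\ge2$. They state the higher-dimensional inequality, and its equivalent form (4) below, as an open problem.
- For $s=1$ and general radial confinement, Shu and Tadmor [18] obtained algebraic rates. On the torus, exponential rates are known for the Coulomb flow towards uniformly positive equilibria [10], where there is no free boundary.

To my knowledge, neither (3) nor a rate of convergence was known for any $n\ge2$ and $0<s<1$.

### New results

Call $\rho\ge0$ *admissible* if $\rho\in L^1\cap L^\infty$ and $\nabla K\rho\in L^2$. We write $M>0$ for its mass.

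**Theorem 1 (spectral gap).** *Let $0<s<1$ and $V=\frac\Lambda2|x|^2$. Then (3) holds for every admissible $\rho$, with*
$$\kappa=\frac{s(1-s)(n-2s)}{5\,(n+2-2s)} .$$

**Theorem 2 (sharp constant).** *Let $0<s\le\frac12$, or let $s=1$ and $n\ge 3$. Then (3) holds with $\kappa=1$ for every $\Lambda$-convex $V$ and every admissible $\rho$.*

The value $\kappa=1$ is optimal, since for quadratic $V$ every translate of $\rho_*$ gives equality.

**Corollary 3.** *For $s$ as in Theorem 2 and $\alpha=\gamma/(2\gamma+2)$, every admissible $\rho$ satisfies*
$$\int\rho K\rho\le C\Big(\int\rho\Big)^{2-3\alpha}\Big(\int\rho|\nabla K\rho|^2\Big)^{\alpha},\tag{4}$$
*where $C$ is the constant that gives equality for $(1-|x|^2)_+^{1-s}$.*

An *energy solution* of (2) is a nonnegative distributional solution of mass $M$, narrowly continuous in $t\ge0$, with $E(v(0))<\infty$. We also require, for every $T$, that $v$ is bounded on $\mathbb R^n\times[0,T]$ and
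$$\int_0^T\!\!\int\big(|\nabla Kv|^2+v|\nabla V|^2\big)<\infty .$$
This class contains the rescaled solutions constructed in [6], and those of [15] started from any positive time (see Section 5).

**Theorem 4.** *Let $s,V,\kappa$ be as in Theorem 1 or Theorem 2. Every energy solution satisfies*
$$\max\Big\{\tfrac12\|v(t)-\rho_*\|^2,\ \tfrac{\kappa\Lambda}2W_2^2(v(t),\rho_*)\Big\}\le E(v(t))-E_*\le e^{-2\kappa\Lambda t}\big(E(v(0))-E_*\big),$$
*where $W_2$ is the Wasserstein distance.*

*In particular, let $0<s<1$, let $u$ be a solution of (1) constructed in [6], and let $u_*$ be the Barenblatt solution of the same mass. For some $\varepsilon=\varepsilon(n,s)>0$ and all $t\ge1$,*
$$\|u(t)-u_*(t)\|_{L^1}+t^{n\beta}\|u(t)-u_*(t)\|_{L^\infty}\le Ct^{-\varepsilon}.$$

For $s\le\frac12$, the rescaled relative entropy of (1) thus decays at least like $(1+t)^{-2/(n+2-2s)}$. Translated Barenblatt solutions attain this rate. Uniqueness of solutions, which is open, is not needed. I do not determine the best $\kappa$ for $\frac12<s<1$.

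### Method

We write $\rho$ as a superposition of equilibrium measures of conductors and prove the inequalities one conductor at a time. For Theorem 2 we compare two conductors by a two-point maximum principle. For Theorem 1 we show that a conductor on which the force $\nabla K\rho+x$ is small has nearly the second moment of a ball.

Several ingredients have precedents. The decomposition is a Riesz version of the Buyarov–Rakhmanov formula [3]. Lower bounds for Riesz transforms by maximum principles appear in [11]. Doubling of variables follows [13], and pairing points at equal levels of two capacitary potentials is familiar from Brunn–Minkowski inequalities for capacity [2, 20]. Lemma 8 is a concentration comparison in the spirit of [12].

## 2. Decomposition into layers

### Standard facts

We use the following facts from Riesz potential theory [14].

**(P1)** A compact set $\Omega$ of positive capacity carries an equilibrium measure $e$. Its potential $U=Ke$ satisfies $U\le1$, with equality quasi-everywhere on $\Omega$. The capacity is $c=c(\Omega)=e(\Omega)$, and we put $\omega=e/c$. One has $c(r\Omega)=r^\gamma c(\Omega)$. If $\Omega_j\downarrow\Omega$, then $e_j\to e$ weakly.

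**(P2)** (Domination principle.) If $\mu,\mu'\ge0$, $\mu$ has finite energy, and $K\mu\le K\mu'$ holds $\mu$-a.e., then $K\mu\le K\mu'$ everywhere.

**(P3)** Let $\Omega$ be a finite union of closed balls and let $\psi\in C^\infty(\mathbb R^n)$. There is a unique signed measure $\sigma_\psi$ of finite energy on $\Omega$ whose potential $H_\psi=K\sigma_\psi$ is continuous and equals $\psi$ on $\Omega$. It is obtained by balayage. The map $\psi\mapsto H_\psi$ is linear and order preserving, $H_1=U$, and $\sigma_\psi(\Omega)=\int\psi\,de$. In particular, $H_\psi^2\le UH_{\psi^2}$.

For $s<1$ we extend potentials to points $X=(x,y)\in\mathbb R^{n+1}$, using the kernel $c_{n,s}|X|^{-\gamma}$. By [4], the extension at height $y>0$ is the convolution of the trace with the probability density
$$\mathcal P_y(x)=Cy^{2s}(|x|^2+y^2)^{-n/2-s}.$$
Off the support of the charge, the extension is smooth, even in $y$, and annihilated by
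$$\mathcal L=\Delta_X+\frac{k-1}{y}\partial_y .$$

Let $\nu$ be the suitably normalized measure $C y^{k-1}dx\,dy$ on $\{y>0\}$. For every finite, compactly supported signed measure $\sigma$ on $\mathbb R^n$,
$$\int K\sigma\,\mathcal L\varphi\,d\nu=-\int\varphi\,d\sigma .\tag{5}$$
Here $\varphi$ is smooth, even in $y$, and compactly supported. By a cutoff argument, compact support may be replaced by $\nabla^j\varphi=O(|X|^{-\gamma-j})$ for $j\le2$.

### Layers

A *layer* is a pair $(\Omega,\mu)$, where $\Omega$ is a compact set of positive capacity and $\mu\ge0$ is a measure on $\Omega$ with $K\mu\in C^1(\mathbb R^n)$. It is *regular* if $\Omega$ is a finite union of closed balls and $\mu\in C_c^\infty(\operatorname{int}\Omega)$.

Every layer is a limit of regular ones. Take finite unions of closed balls $\Omega_j\downarrow\Omega$ with $\Omega\subset\operatorname{int}\Omega_j$, and sufficiently fine mollifications $\mu_j$ of $\mu$. Then
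$$c(\Omega_j)\to c(\Omega),\qquad \omega_j\to\omega\ \text{weakly},\qquad\nabla K\mu_j\to\nabla K\mu\ \text{locally uniformly}.\tag{6}$$

**Lemma 5.** *Let $0\le\rho\in C_c^\infty$ have mass $M>0$. There are layers $(\Omega_m,\mu_m)$, $0<m<M$, such that $\mu_m$ has mass $m$ and $\nabla K\mu_m=\nabla K\rho$ on $\Omega_m$. Their capacities $c_m$ and normalized equilibrium measures $\omega_m$ satisfy*
$$\rho=\int_0^M\omega_m\,dm,\qquad\tfrac12\|\rho\|^2=\int_0^M\frac m{c_m}\,dm .$$

*Proof.* Let $p=K\rho$ and $L=\max p$. For $0<\ell<L$, solve the obstacle problem for $(-\Delta)^s$ with obstacle $p-\ell$ and limit $0$ at infinity. Multiplying the obstacle by a cutoff equal to $1$ on $\{p\ge\ell\}$ does not change the solution. So by [19], or the classical theory when $s=1$, the solution is a $C^1$ potential $p^\ell=K\mu^\ell\ge p-\ell$. The measure $\mu^\ell\ge0$ is nonzero and is supported on the compact set $\Omega^\ell=\{p^\ell=p-\ell\}$. On this set $p^\ell-p$ is minimal, so $\nabla p^\ell=\nabla p$ there.

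Put $p^0=p$ and $p^L=0$. Let $e^\ell,U^\ell,c^\ell$ be associated with $\Omega^\ell$ as in (P1). For $\ell'\in[0,L]$, the inequality
$$p^{\ell'}\ge p^\ell+(\ell-\ell')U^\ell$$
holds quasi-everywhere on $\Omega^\ell$. By (P2) it holds everywhere; when $\ell'>\ell$, first move the last term to the left.

Thus $\ell\mapsto p^\ell(x)$ is convex, with subgradient $-U^\ell(x)$. It is continuous at the endpoints, because $p-\ell\le p^\ell\le p$ and $0\le p^\ell\le L-\ell$. Hence $p^\ell=\int_\ell^LU^{\ell'}d\ell'$, and therefore
$$\mu^\ell=\int_\ell^Le^{\ell'}d\ell',\qquad\rho=\int_0^Le^\ell\,d\ell .$$

The mass $m(\ell)=\int_\ell^Lc^{\ell'}d\ell'$ of $\mu^\ell$ decreases strictly from $M$ to $0$. Moreover,
$$\int p\,de^\ell=\int(p^\ell+\ell)\,de^\ell=\int U^\ell d\mu^\ell+\ell c^\ell=m(\ell)+\ell c^\ell .$$
By Fubini, $\int_0^L\ell c^\ell d\ell=\int_0^Lm(\ell)\,d\ell$, so $\|\rho\|^2=2\int_0^Lm(\ell)\,d\ell$. Changing variables by $dm=-c^\ell d\ell$ finishes the proof. ∎

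## 3. A two-point maximum principle

**Proposition 6.** *Let $s\le\frac12$ or $s=1$. Let $(\Omega,\mu)$ be a layer of mass $m$, and let $\tilde\Omega$ be a compact set of capacity $\tilde c>0$. Suppose that $\psi,\tilde\psi\in C(\mathbb R^n)$ satisfy*
$$\psi(x)+\tilde\psi(\tilde x)\ge-\nabla K\mu(x)\cdot\tilde x\qquad\text{on }\Omega\times\tilde\Omega .\tag{7}$$
*Then*
$$\int\psi\,d\omega+\int\tilde\psi\,d\tilde\omega\ \ge\ \frac{\gamma m}{c}\Big(\frac{\tilde c}{c}\Big)^{1/\gamma}\ \ge\ (\gamma+1)\frac mc-\frac m{\tilde c}.$$

*Proof.* Put $r=(c/\tilde c)^{1/\gamma}$. The second inequality is the weighted arithmetic–geometric mean inequality $\gamma/r+r^\gamma\ge\gamma+1$.

For the first, we may assume by (6) that the layer is regular, that $\tilde\Omega$ is a finite union of balls, and that $\psi,\tilde\psi$ are smooth. Indeed, these approximations preserve (7) up to an additive $o(1)$. Replacing $\tilde\Omega,\psi,\tilde\psi$ by $r\tilde\Omega,\ r\psi,\ r\tilde\psi(\cdot/r)$, we may also assume $\tilde c=c$.

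First let $s\le\frac12$, so that $k\ge1$. Let $P$ be the extension of $K\mu$. For $y,\tilde y\ge0$, define
$$\Theta(X,\tilde X)=-\nabla P(X)\cdot\tilde X-H_\psi(X)-\tilde H_{\tilde\psi}(\tilde X),$$
where $\nabla$ is the gradient in $\mathbb R^{n+1}$. For $0<\tau<1$, put
$$\Theta^*(\tau)=\max\{\Theta(X,\tilde X):U(X)=\tilde U(\tilde X)=\tau\}.$$

**Step 1: if $\tau_1<\tau<\tau_2$, then $\Theta^*(\tau)\le\max\{\Theta^*(\tau_1),\Theta^*(\tau_2)\}$.**

On the compact set where $y,\tilde y\ge0$ and $U(X),\tilde U(\tilde X)\in[\tau_1,\tau_2]$, maximize
$$\Theta_\varepsilon=\Theta-\varepsilon^{-1}\big(U(X)-\tilde U(\tilde X)\big)^2+\varepsilon\big(y+\tilde y+|X|^2+|\tilde X|^2\big).$$
Suppose that both $U$ and $\tilde U$ lie in $(\tau_1,\tau_2)$ at a maximum point.

Since $\mu\ge0$, we have $P_y\le0$, and $P_{yy}\le0$ at $y=0$. If $y=0$, evenness gives $\partial_y\Theta_\varepsilon=-P_{yy}\tilde y+\varepsilon>0$. If $\tilde y=0$, then $\partial_{\tilde y}\Theta_\varepsilon=-P_y+\varepsilon>0$. So $y,\tilde y>0$, and the maximum is interior.

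At this point put $a=\nabla U(X)$ and $b=\nabla\tilde U(\tilde X)$. Both are nonzero, because their last components are negative. Define the matrix
$$C=(a\cdot b)\,\mathrm{Id}+ba^{T}-ab^{T}.$$
On a plane containing $a$ and $b$, it is $|a||b|$ times a rotation. On the orthogonal complement, it is multiplication by $a\cdot b$. Hence
$$\|C\|_{\rm op}\le|a||b|,\qquad Ca=|a|^2b,\qquad C+C^T=2(a\cdot b)\,\mathrm{Id}.\tag{8}$$

With $a,b,C$ frozen, consider the operator
$$\mathcal A=|b|^2\mathcal L_X+|a|^2\mathcal L_{\tilde X}+2\sum_{i,j}C_{ij}\,\partial_{\tilde X_i}\partial_{X_j}.$$
By the first relation in (8) it is degenerate elliptic, so $\mathcal A\Theta_\varepsilon\le0$ at the maximum.

The operator $\mathcal A$ annihilates $H_\psi$, $\tilde H_{\tilde\psi}$, $U$ and $\tilde U$. By the second relation in (8),
$$\mathcal A(U-\tilde U)^2=4|a|^2|b|^2-4\,b\cdot Ca=0 .$$
For the remaining term of $\Theta$, we have $\mathcal LP_{x_i}=0$, $\mathcal L\tilde x_i=0$, and
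$$\mathcal LP_y=\frac{k-1}{y^2}P_y,\qquad\mathcal L\tilde y=\frac{k-1}{\tilde y},\qquad\sum_{i,j}C_{ij}P_{ij}=(a\cdot b)\Delta P=-(a\cdot b)\frac{k-1}yP_y .$$
The last identity uses the third relation in (8). Adding these contributions gives a perfect square:
$$\mathcal A\big(-\nabla P(X)\cdot\tilde X\big)=(k-1)\,\frac{-P_y}{\tilde y}\,\Big|a-\frac{\tilde y}{y}\,b\Big|^2\ge0 .\tag{9}$$
Finally, $\mathcal L(y+|X|^2)=(k-1)/y+2N>0$. So $\mathcal A\Theta_\varepsilon>0$, a contradiction.

Thus at every maximum point, one of $U,\tilde U$ belongs to $\{\tau_1,\tau_2\}$. As $\varepsilon\to0$, the penalty forces $U-\tilde U\to0$ at these points. Step 1 follows.

**Step 2: $\limsup_{\tau\to1}\Theta^*(\tau)\le0$.**

Let $U(X_j)=\tilde U(\tilde X_j)\uparrow1$. By the strong maximum principle, a subsequence of $(X_j,\tilde X_j)$ converges to some $(x,\tilde x)\in\Omega\times\tilde\Omega$. The functions $\nabla_xP$, $H_\psi$ and $\tilde H_{\tilde\psi}$ are continuous. In view of (7), it suffices to show that $P_y(X_j)\tilde y_j\to0$.

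This is clear if $x\notin\operatorname{supp}\mu$. Otherwise $x\in\operatorname{int}\Omega$, and the Poisson formula gives
$$C^{-1}\tilde y_j^{2s}\le1-\tilde U(\tilde X_j)=1-U(X_j)\le Cy_j^{2s}.$$
Since $\mu$ is bounded, $|P_y|\le Cy^{2s-1}$. Hence $|P_y(X_j)|\tilde y_j\le Cy_j^{2s}\to0$.

**Step 3: the limit $\tau\to0$.**

At infinity, both $U$ and $\tilde U$ are asymptotic to $c\,c_{n,s}|X|^{-\gamma}$. So, uniformly on $\{U=\tilde U=\tau\}$ as $\tau\to0$, we have $|\tilde X|/|X|\to1$ and
$$\frac{\Theta}{\tau}=\frac{\gamma m}c\,\frac{X\cdot\tilde X}{|X||\tilde X|}-\int\psi\,d\omega-\int\tilde\psi\,d\tilde\omega+o(1).$$
In particular $\Theta^*(\tau)\to0$. Steps 1 and 2 now give $\Theta^*\le0$ on $(0,1)$. Taking $X$ and $\tilde X$ on the same ray in the last display proves the proposition.

**The case $s=1$.** Use the same proof in $\mathbb R^n$, with $\mathcal L=\Delta$ and without the variables $y,\tilde y$. The right side of (9) is then zero, and Step 2 follows from continuity. The vectors $a,b$ may now vanish. If only one does, the argument is unchanged. If both do, use $\mathcal A=\Delta_X+\Delta_{\tilde X}$. ∎

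## 4. A stability estimate for all $0<s<1$

For $\frac12<s<1$, the sign in (9) is reversed, so a different argument is needed.

For a compact set $\Omega$ of positive capacity, choose $R$ with $c(\bar B_R)=c(\Omega)$, and put
$$S=\int|x|^2d\omega,\qquad S_*=\frac nNR^2 .$$
We will see that $S_*$ is the value of $S$ for $\bar B_R$.

**Proposition 7.** *Let $0<s<1$, and let $(\Omega,\mu)$ be a layer of mass $m$. Then*
$$\int x\cdot\nabla K\mu\,d\omega=-\frac{\gamma m}c\tag{10}$$
*and*
$$0\le S-S_*\le\frac4{s(1-s)}\int|\nabla K\mu+x|^2d\omega .\tag{11}$$

By (6), we may assume that the layer is regular. Then $x\cdot\nabla K\mu=K(x\cdot\nabla\mu+2s\mu)$. Integrating against $e$, and using $U=1$ on $\Omega$, gives (10).

To prove (11), rescale space and $\mu$ so that $R=1$. Write $U_B$ for the capacitary potential of $\bar B_1$, and put
$$D=S-S_*,\qquad\mathcal I=\int|\nabla K\mu+x|^2d\omega,\qquad \bar\nu=\nu/c .$$
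For $0<\tau<1$, define
$$Z(\tau)=\int(U-\tau)_+\,d\bar\nu,\qquad Z_*(\tau)=\int(U_B-\tau)_+\,d\bar\nu .$$

**Lemma 8.** $Z\le Z_*$.

*Proof.* Let $U^\#$ be the symmetric decreasing rearrangement of $U(\cdot,0)$. Fix $0<\vartheta<1$ and put
$$\Phi(r)=|B_r|^{-1}\int_{B_r}(\vartheta U^\#-U_B)\,dx .$$
Then $\Phi<0$ on $(0,1]$, and $\Phi\to0$ at infinity. Suppose $\Phi$ is positive somewhere. It then attains its maximum at some $r>1$.

Let $g_t$ be the kernel of $e^{-t(-\Delta)^s}$, a symmetric decreasing probability density. We have $U=g_h*U+\int_0^hg_t*e\,dt$. Integrate this over sets of volume $|B_r|$ and apply the Riesz rearrangement inequality. This gives
$$\int_{B_r}U^\#\le\int U^\#\,(g_h*1_{B_r})+hc .$$
The equilibrium measure of $\bar B_1$ has mass $c$ and is supported inside $B_r$. Hence, as $h\to0$,
$$\int_{B_r}U_B=\int U_B\,(g_h*1_{B_r})+h(c+o(1)).$$

The function $g_h*1_{B_r}$ is a positive superposition of indicators of centred balls, and its integral is $|B_r|$. By the choice of $r$,
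$$\int(\vartheta U^\#-U_B)(g_h*1_{B_r})\le\Phi(r)|B_r| .$$
The last three displays give $0\le\vartheta c-c+o(1)$, a contradiction. So $\Phi\le0$. Letting $\vartheta\to1$, we get $\int U^\#g\le\int U_Bg$ for every symmetric decreasing $g\in L^1$.

Now fix $y>0$. Let $A=\{U(\cdot,y)>\tau\}$, and let $A^\#$ be the centred ball of the same volume. By the Riesz inequality again,
$$\int_A(U(x,y)-\tau)\,dx\le\int U^\#\,(\mathcal P_y*1_{A^\#})-\tau|A|\le\int_{A^\#}(U_B(x,y)-\tau)\,dx .$$
Integrating against $y^{k-1}dy$ proves the lemma. ∎

*Proof of (11).*

**Step 1: averages over level sets.**

Define $\langle\varphi\rangle(\tau)$ by
$$\int h(U)\varphi\,d\bar\nu=\int_0^1h\,\langle\varphi\rangle\,d\tau\qquad\text{for all }h\in C_c^\infty(0,1).$$
This density exists because $U_y<0$ for $y>0$.

Given $h$, put $\chi(t)=\int\min(t,\tau)h(\tau)\,d\tau$. The function $\chi(U)$ is smooth, since it is constant near $\Omega$, and $\mathcal L\chi(U)=-h(U)|\nabla U|^2$. Integrating by parts and using (5), we obtain, for smooth $\varphi$ even in $y$,
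$$\langle\varphi|\nabla U|^2\rangle=\int\varphi\,d\omega+\int(U-\tau)_+\,\mathcal L\varphi\,d\bar\nu .\tag{12}$$
No decay of $\varphi$ is needed, because each term involves only a bounded set. Applying (5) with $\varphi=\chi(U)$ and $\sigma=\sigma_\psi$ also gives
$$\langle H_\psi|\nabla U|^2\rangle=\tau\int\psi\,d\omega .\tag{13}$$

The first row below follows from (12). The second follows from $Z'=-\bar\nu\{U>\tau\}$ and integration by parts.
$$\begin{aligned}
&\langle|\nabla U|^2\rangle=1,&&\langle|x|^2|\nabla U|^2\rangle=S+2nZ,&&\langle y^2|\nabla U|^2\rangle=2kZ,\\
&\langle1\rangle=Z'',&&\langle x\cdot\nabla_xU\rangle=nZ',&&\langle yU_y\rangle=kZ'.
\end{aligned}\tag{14}$$

**Step 2: the ball.**

Let $\Pi(\lambda)=C(1+\lambda)^{n/2}\lambda^{k/2}$, normalized so that $\int_0^\infty d\lambda/\Pi=1$. Define $\lambda=\lambda(\tau)$ by
$$\tau=\int_\lambda^\infty\frac{dt}{\Pi(t)} .$$
Primes denote derivatives in $\tau$, so $\lambda'=-\Pi$.

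The level set $\{U_B=\tau\}$ is the spheroid
$$\frac{|x|^2}{1+\lambda}+\frac{y^2}\lambda=1 .\tag{15}$$
Indeed, the function $\lambda(X)$ defined by (15) satisfies $\mathcal L\lambda=\frac12\big(\frac n{1+\lambda}+\frac k\lambda\big)|\nabla\lambda|^2$. So $\int_{\lambda(X)}^\infty dt/\Pi$ is annihilated by $\mathcal L$ off $\bar B_1$, equals $1$ on $\bar B_1$, and vanishes at infinity. It therefore equals $U_B$.

The weighted volume enclosed by (15) is proportional to $\Pi$, so $Z_*$ is proportional to $\lambda$. Multiply (15) by $|\nabla U_B|^2$ and use (14) for the ball. The resulting identity holds for all $\lambda$. It shows that the ball has second moment $n/N=S_*$, and that
$$Z_*=\frac\lambda{2N}.$$

Now put
$$F=\frac2\Pi,\qquad\theta=\lambda F,\qquad f(\tau)=\int_0^\tau\frac{dt}{1+\lambda(t)} .$$
Direct differentiation gives
$$F'=\frac n{1+\lambda}+\frac k\lambda,\qquad FF''=\frac{2n}{(1+\lambda)^2}+\frac{2k}{\lambda^2},\qquad Ff''=2f'^2,\qquad\theta'=\gamma-nf'.\tag{16}$$
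Since $\theta$ vanishes at $0$ and at $1$, we have $\theta=\gamma\tau-nf$ and $f(1)=\gamma/n$. Also $f'(1)=1$.

Integration by parts gives $\int_0^1 ff''=\int_0^1(f'-f'^2)$. Evaluating a Beta integral, we find
$$b_0:=\int_0^1ff''\,d\tau=\frac12\int_0^1\theta f''\,d\tau=\int_0^1\frac{\lambda\,d\tau}{(1+\lambda)^2}=\frac{B(s+1,\frac\gamma2+1)}{B(s,\frac\gamma2)}=\frac{2s\gamma}{n(n+2)} .$$

**Step 3: two defect fields.**

Evaluate the functions of Step 2 at $\tau=U(X)$, and define
$$G=|\nabla U|\Big(\frac x{1+\lambda},\frac y\lambda\Big)+F\frac{\nabla U}{|\nabla U|},\qquad J=\mathcal L\big(xf(U)\big)=f''|\nabla U|^2x+2f'\nabla_xU .$$
Both vanish when $\Omega=\bar B_1$. If $G_x$ denotes the first $n$ components of $G$, then
$$J=\Pi f'|\nabla U|\,G_x .\tag{17}$$

At infinity, $\nabla^j(xf(U))=O(|X|^{1-N-j})$ for $j\le2$. On bounded sets, $|J|\le C(1+|\nabla U|^2)$. Hence $J\in L^1(\nu)$, by (14).

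Put $Y=Z_*-Z$. By Lemma 8, $0\le Y\le\lambda/(2N)$. We claim that $D\ge0$ and
$$\int\lambda|G|^2d\bar\nu=\int f(U)\,x\cdot J\,d\bar\nu=b_0D+2n\int_0^1f'^2Y\,d\tau=:Q .\tag{18}$$

By (14) and (16),
$$\langle|G|^2\rangle=\frac{S+2nZ}{(1+\lambda)^2}+\frac{2kZ}{\lambda^2}+2FF'Z'+F^2Z''=F\big(FZ+\tfrac12Sf\big)'' .$$
The function $FZ_*+\frac12S_*f=\gamma\tau/(2N)$ is linear. Therefore
$$\langle|G|^2\rangle=F\delta'',\qquad\text{where }\ \delta=\tfrac12Df-FY .$$
In particular, $\delta$ is convex. Since $U/U_B\to1$ at infinity, $Z/Z_*\to1$ as $\tau\to0$, and so $\delta=o(\tau)$. Hence $\delta\ge0$. As $Y\ge0$, it follows that $D\ge0$.

The first integral in (18) equals $\int_0^1\theta\delta''\,d\tau$. Integrate the term containing $FY$ by parts twice. We have $0\le FY\le\theta/(2N)$, and $\theta$ is Lipschitz and vanishes at both endpoints. By the mean value theorem, $(FY)'$ is bounded along suitable sequences tending to $0$ and to $1$. The boundary terms vanish along these sequences. Since $-\theta''F=2nf'^2$, the first integral equals $Q$.

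By (14), the second integral in (18) equals
$$\int_0^1f\big[Sf''+2n(f'Z)'\big]d\tau .$$
The bracket vanishes when $(S,Z)=(S_*,Z_*)$, so it equals $Df''-2n(f'Y)'$. One integration by parts gives $Q$ again, since $ff'Y$ vanishes at both endpoints. This proves (18).

**Step 4: $J$ is orthogonal to the force.**

Let $P$ be the extension of $K\mu$. We show that
$$\int J\cdot\nabla_xP\,d\bar\nu=0 .\tag{19}$$

Let $h_\varepsilon\in C_c^\infty(1-\varepsilon,1)$ be a probability density. Put $\chi_\varepsilon(\tau)=\int_\tau^1h_\varepsilon$ and $f_\varepsilon(\tau)=\int_0^\tau f'\chi_\varepsilon$. Then $xf_\varepsilon(U)$ is smooth, and
$$\mathcal L\big(xf_\varepsilon(U)\big)=\chi_\varepsilon(U)J-xf'(U)h_\varepsilon(U)|\nabla U|^2 .$$
Apply (5) with $\sigma=\partial_i\mu$ and $\varphi=x_if_\varepsilon(U)$, and sum over $i$. This gives
$$\int\nabla_xP\cdot\mathcal L\big(xf_\varepsilon(U)\big)\,d\bar\nu=\frac{nmf_\varepsilon(1)}c\longrightarrow\frac{\gamma m}c .$$
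By (12), the measures $h_\varepsilon(U)|\nabla U|^2\bar\nu$ converge weakly to $\omega$, and their supports are uniformly bounded. Therefore
$$\int J\cdot\nabla_xP\,d\bar\nu=\frac{\gamma m}c+\int x\cdot\nabla K\mu\,d\omega ,$$
which is zero by (10).

**Step 5: conclusion.**

Let $H=(H_{x_1},\dots,H_{x_n})$ and $w=xf(U)-\frac\gamma nH$. The field $w$ is continuous and vanishes on $\Omega$ and at infinity. Off $\Omega$, it satisfies $\mathcal Lw=J$.

Test the $i$-th equation with $\operatorname{sgn}(w_i)(|w_i|-\varepsilon)_+$, which has compact support away from $\Omega$. Letting $\varepsilon\to0$ gives $\int w\cdot J\,d\bar\nu\le0$. Together with (18) and (19), this yields
$$Q\le\frac\gamma n\int J\cdot H\,d\bar\nu=\frac\gamma n\int J\cdot(H+\nabla_xP)\,d\bar\nu .$$

The $i$-th component of $H+\nabla_xP$ is $H_\psi$ with $\psi=x_i+\partial_iK\mu$. By (P3) and (13),
$$\big\langle|H+\nabla_xP|^2|\nabla U|^2\big\rangle\le\tau^2\,\mathcal I .$$
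Now (17), (18) and the Cauchy–Schwarz inequality give
$$Q\le\frac\gamma n\,Q^{1/2}(b_1\mathcal I)^{1/2},\qquad b_1=\int_0^1\frac{\Pi^2f'^2\tau^2}\lambda\,d\tau=\int_0^\infty\frac{\Pi\,\tau^2}{\lambda(1+\lambda)^2}\,d\lambda .$$

To bound $b_1$, we use the two estimates
$$\Pi\tau\le\int_\lambda^\infty\Big(\frac{1+\lambda}{1+t}\Big)^{N/2}dt=\frac{2(1+\lambda)}\gamma,\qquad\frac d{d\lambda}\frac\Pi{1+\lambda}\ge\frac k2\,\frac\Pi{\lambda(1+\lambda)^2}.$$
The second uses $n\ge2$. Integrating by parts,
$$b_1\le\frac4k\int_0^\infty\frac{\tau\,d\lambda}{1+\lambda}\le\frac8{k\gamma}\int_0^\infty\frac{d\lambda}\Pi=\frac8{k\gamma}.$$
Hence $b_0D\le Q\le(\gamma/n)^2b_1\mathcal I$, which gives
$$D\le\frac{2(n+2)}{ns(1-s)}\,\mathcal I\le\frac4{s(1-s)}\,\mathcal I .\qquad∎$$

## 5. Proofs of the main results

### Reduction to smooth densities

It suffices to prove (3) for $0\le\rho\in C_c^\infty$. To see this, put $r=(1-2s)_+$. By Plancherel's theorem, admissible densities lie in $H^r$, and
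$$\|\sigma\|+\|\nabla K\sigma\|_{L^2}\le C\big(\|\sigma\|_{L^1}+\|\sigma\|_{H^r}\big).\tag{20}$$

Let $\rho$ be admissible with $I(\rho)<\infty$. Then $\int\rho|\nabla V|^2<\infty$. Since $V-\min V\le|\nabla V|^2/(2\Lambda)$, also $\int|V|\rho<\infty$.

Cut off, mollify and normalize the mass. This gives uniformly bounded $\rho_j\in C_c^\infty$ converging to $\rho$ almost everywhere, in $H^r$, and in $L^1\big((1+|\nabla V|^2)dx\big)$. By (20), $E(\rho_j)\to E(\rho)$ and $I(\rho_j)\to I(\rho)$.

For $\rho\in C_c^\infty$, the homogeneity of the kernel gives
$$\int\rho\;x\cdot\nabla K\rho=-\frac\gamma2\|\rho\|^2.\tag{21}$$

### Proof of Theorem 1

Replacing $\rho$ by $\rho/\Lambda$, we may assume $\Lambda=1$. Let $S_m$ and $\mathcal I_m$ be the quantities of Section 4 for the layers of Lemma 5. Then
$$E(\rho)=\int_0^M\Big(\frac m{c_m}+\frac{S_m}2\Big)dm,\qquad I(\rho)=\int_0^M\mathcal I_m\,dm .$$
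Put
$$\eta(m)=\min_{R>0}\Big(\frac m{c(\bar B_R)}+\frac{nR^2}{2N}\Big).$$
By the lower bound in (11), every smooth compactly supported density of mass $M$ has entropy at least $\int_0^M\eta\,dm$. Mollifying $\rho_*$, we get $E_*\ge\int_0^M\eta\,dm$. So it suffices to show that each layer satisfies
$$\frac mc+\frac S2-\eta(m)\le\frac{\mathcal I}{2\kappa}.\tag{22}$$

Let $q=\gamma m/c$, and define
$$\Psi(\sigma)=\inf_{r>0}\Big(\frac q\gamma r^{-\gamma}+\frac\sigma2r^2\Big),$$
so that $\eta(m)=\Psi(S_*)$. By (10) and the Cauchy–Schwarz inequality, $(q-S)^2\le S\mathcal I$. Using $r^{-\gamma}\ge1-\gamma(r-1)$, we find
$$\Psi(S)\ge\frac q\gamma+\frac S2-\frac{(q-S)^2}{2S}\ge\frac q\gamma+\frac S2-\frac{\mathcal I}2 .$$

The function $\Psi$ is concave and nonnegative on $[0,\infty)$, so $\Psi(S_*)\ge(S_*/S)\Psi(S)$. Write $D=S-S_*\in[0,S]$ and use $q\le S+\sqrt{S\mathcal I}$. The left side of (22) is then at most
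$$\frac DS\Big(\frac q\gamma+\frac S2\Big)+\frac{\mathcal I}2\le\frac{D+\sqrt{D\mathcal I}}\gamma+\frac{D+\mathcal I}2 .$$
By (11), $D\le C_0\mathcal I$ with $C_0=4/(s(1-s))\ge16$. So the last expression is at most
$$\frac54C_0\Big(\frac1\gamma+\frac12\Big)\mathcal I=\frac{5N}{2\gamma s(1-s)}\,\mathcal I=\frac{\mathcal I}{2\kappa}.\qquad∎$$

### Proof of Theorem 2

Let $\rho,\tilde\rho\in C_c^\infty$ be nonnegative with mass $M$, and let $p=K\rho$. Put
$$\psi=\frac1{2\Lambda}|\nabla p+\nabla V|^2-x\cdot\nabla p-V,\qquad\tilde\psi=V .$$
With $\xi=\nabla p(x)+\nabla V(x)$, the $\Lambda$-convexity of $V$ gives
$$\psi(x)+\tilde\psi(\tilde x)+\nabla p(x)\cdot\tilde x\ge\frac{|\xi|^2}{2\Lambda}+\xi\cdot(\tilde x-x)+\frac\Lambda2|\tilde x-x|^2\ge0 .$$

Decompose both densities by Lemma 5. Since $\nabla K\mu_m=\nabla p$ on $\Omega_m$, Proposition 6 applies to $(\Omega_m,\mu_m)$ and $\tilde\Omega_m$. Integrating in $m$, we obtain
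$$\int\psi\rho+\int V\tilde\rho\ge\frac{\gamma+1}2\|\rho\|^2-\frac12\|\tilde\rho\|^2 .$$
By (21), this is exactly $I(\rho)/(2\Lambda)\ge E(\rho)-E(\tilde\rho)$. Finally, let $\tilde\rho$ run through mollifications of $\rho_*$. ∎

### Proof of Corollary 3

Let $\rho\in C_c^\infty$ and $V=\frac\Lambda2|x|^2$. Expanding Theorem 2 with (21) gives
$$\int\rho|\nabla K\rho|^2\ge\Lambda(\gamma+1)\|\rho\|^2-2\Lambda E_* .$$
Equality holds for $\rho_*$. As $\Lambda$ varies, $\rho_*$ runs through all Barenblatt profiles of mass $M$, so we can choose $\Lambda$ with $\|\rho_*\|=\|\rho\|$. Then
$$\int\rho|\nabla K\rho|^2\ge\int\rho_*|\nabla K\rho_*|^2 .$$
This is (4), because the ratio of the two sides of (4) is invariant under dilations and under multiplication by constants. The general case follows by approximation, using (20). ∎

### Proof of Theorem 4

Let $v$ be an energy solution, and put $j=v\nabla(Kv+V)$. Then $j\in L^1\cap L^2(\mathbb R^n\times(0,T))$. For an even mollifier $\zeta_\varepsilon$,
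$$\frac d{dt}\,\frac12\|\zeta_\varepsilon*v\|^2=-\int j\cdot(\zeta_\varepsilon*\zeta_\varepsilon*\nabla Kv).$$
Since $\nabla Kv\in L^2$, we may integrate in time and let $\varepsilon\to0$. Testing (2) with smooth truncations of $V$ similarly gives $\frac d{dt}\int Vv=-\int j\cdot\nabla V$.

Thus $h(t)=E(v(t))-E_*$ is absolutely continuous, with $h'=-I(v)$. The density $v(t)$ is admissible for almost every $t$. So (3) gives $h'\le-2\kappa\Lambda h$, which is the exponential decay.

Next,
$$h=\tfrac12\|v-\rho_*\|^2+\int(K\rho_*+V)\,d(v-\rho_*),$$
and the last term is nonnegative by the minimality of $\rho_*$. Hence $\frac12\|v-\rho_*\|^2\le h$, and $v(t)\to\rho_*$. As in [16], the continuity equation and (3) then give
$$W_2(v(t),\rho_*)\le\int_t^\infty\sqrt{I(v)}\le\int_t^\infty\frac{-h'}{\sqrt{2\kappa\Lambda h}}=\sqrt{\frac{2h(t)}{\kappa\Lambda}} ,$$
where the integrals stop if $h$ reaches zero.

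Finally, consider the solutions of (1) constructed in [6]. They are bounded, conserve mass, and lie in $L^2_t\dot H^{1-s}_x$ (see [7, Proposition 2.1]). By (20), $\nabla Ku\in L^2(\mathbb R^n\times(0,T))$. The velocity therefore lies in $L^2(u\,dx\,dt)$, so the second moment is locally bounded in time. Hence the rescaled solution $v$ is an energy solution. The same holds, from any positive time on, for the solutions of [15, Theorem 1.1].

By [5], as used in [7], $v(t)$ is bounded in some $C^a(\mathbb R^n)$, with $a=a(n,s)>0$, uniformly for $t$ bounded away from $0$. Its second moment is bounded by the entropy estimate. For $z=v(t)-\rho_*$ and all $r,R>0$, mollification at scale $r$ and splitting at radius $R$ give
$$\|z\|_{L^\infty}\le Cr^a+Cr^{-n/2-s}\|z\|,\qquad\|z\|_{L^1}\le CR^n\|z\|_{L^\infty}+CR^{-2}.$$
Optimizing in $r$ and $R$ shows that both norms decay exponentially. Returning to the original variables gives the last assertion. ∎

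## References

1. P. Biler, C. Imbert, G. Karch, *The nonlocal porous medium equation: Barenblatt profiles and other weak solutions*, Arch. Ration. Mech. Anal. 215 (2015).
2. C. Borell, *Capacitary inequalities of the Brunn–Minkowski type*, Math. Ann. 263 (1983).
3. V. Buyarov, E. Rakhmanov, *Families of equilibrium measures in an external field on the real axis*, Sb. Math. 190 (1999).
4. L. Caffarelli, L. Silvestre, *An extension problem related to the fractional Laplacian*, Comm. Partial Differential Equations 32 (2007).
5. L. Caffarelli, F. Soria, J. L. Vázquez, *Regularity of solutions of the fractional porous medium flow*, J. Eur. Math. Soc. 15 (2013). For $s=1/2$: L. Caffarelli, J. L. Vázquez, St. Petersburg Math. J. 27 (2016).
6. L. Caffarelli, J. L. Vázquez, *Nonlinear porous medium flow with fractional potential pressure*, Arch. Ration. Mech. Anal. 202 (2011).
7. L. Caffarelli, J. L. Vázquez, *Asymptotic behaviour of a porous medium equation with fractional diffusion*, Discrete Contin. Dyn. Syst. 29 (2011); arXiv:1004.1096.
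8. J. A. Carrillo, Y. Huang, M. C. Santos, J. L. Vázquez, *Exponential convergence towards stationary states for the 1D porous medium equation with fractional pressure*, J. Differential Equations 258 (2015); arXiv:1407.4392.
9. J. A. Carrillo, G. Toscani, Indiana Univ. Math. J. 49 (2000); F. Otto, Comm. Partial Differential Equations 26 (2001); M. Del Pino, J. Dolbeault, J. Math. Pures Appl. 81 (2002).
10. L. Chizat et al., *Quantitative convergence of Wasserstein gradient flows of kernel mean discrepancies*, arXiv:2603.01977.
11. V. Eiderman, F. Nazarov, A. Volberg, *The $s$-Riesz transform of an $s$-dimensional measure in $\mathbb R^2$ is unbounded for $1<s<2$*, J. Anal. Math. 122 (2014).
12. V. Ferone, B. Volzone, *Symmetrization for fractional elliptic problems: a direct approach*, Arch. Ration. Mech. Anal. 239 (2021).
13. H. Ishii, P.-L. Lions, *Viscosity solutions of fully nonlinear second-order elliptic partial differential equations*, J. Differential Equations 83 (1990).
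14. N. S. Landkof, *Foundations of Modern Potential Theory*, Springer, 1972.
15. S. Lisini, E. Mainini, A. Segatti, *A gradient flow approach to the porous medium equation with fractional pressure*, Arch. Ration. Mech. Anal. 227 (2018); arXiv:1606.06787.
16. F. Otto, C. Villani, *Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality*, J. Funct. Anal. 173 (2000).
17. S. Serfaty, *Lectures on Coulomb and Riesz gases*, arXiv:2407.21194.
18. R. Shu, E. Tadmor, *Newtonian repulsion and radial confinement: convergence towards steady state*, arXiv:2009.13063.
19. L. Silvestre, *Regularity of the obstacle problem for a fractional power of the Laplace operator*, Comm. Pure Appl. Math. 60 (2007).
20. *Brunn–Minkowski inequalities for Riesz capacity in all dimensions*, arXiv:2611.19258.
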